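\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Dynamical critical exponents for the Ising model on trees and the
Sherrington--Kirkpatrick spin glass}
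\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exponents of critical slowing down for the Glauber dynamics of
the Ising model on a $b$-ary tree with $h$ generations. At the reconstruction
threshold, the relaxation time is $O(h^2)$ and the mixing time is $O(h^3)$ under
every boundary condition. This matches the lower bounds of Ding, Lubetzky and
Peres for the free boundary and answers their question. The constant in our
Poincar\'e inequality does not depend on $b$, which leads to an application to
the Sherrington--Kirkpatrick model. In the thermodynamic limit its equilibrium
autocorrelation is of order $t^{-1/2}$ at $\beta=1$, and has an exponential
decay rate of order $(1-\beta)^2$ for $\beta<1$, as predicted in physics.
\end{abstract}

\section{Introduction}

The Glauber dynamics of a spin system resamples each spin, at rate one, from its
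conditional law given the others. It slows down near a phase transition, and the
slowdown is expected to obey power laws. For the Sherrington--Kirkpatrick (SK)
spin glass, the prediction is that the equilibrium autocorrelation of a spin
decays like $t^{-1/2}$ at the critical point $\beta=1$, and that its relaxation
time diverges like $(1-\beta)^{-2}$ as $\beta\uparrow1$. It goes back to
Kirkpatrick and Sherrington \cite{KS78} and, for soft spins, to Sompolinsky and
Zippelius \cite{SZ82}. Szamel \cite{Sz26} has recently derived it for the
Glauber dynamics by a non-rigorous cavity method. The counterpart of this
transition at finite degree is the reconstruction threshold of the Ising model
on a regular tree, which is also the critical point of the Bethe lattice spin
glass.

Much less has been proved. On a tree with $h$ generations, Berger, Kenyon,
Mossel and Peres \cite{BKMP} showed that the relaxation time is bounded on the
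high temperature side of the threshold and exponential in $h$ on the other
side; see also \cite{MSW}. At the threshold, Ding, Lubetzky and Peres \cite{DLP}
bounded the relaxation and mixing times by an unspecified power of $h$. For the
free boundary they obtained lower bounds of order $h^2$ and $h^3$, and asked
whether these are the true orders. For spin glasses, the Langevin dynamics of
the spherical model can be solved \cite{BDG}, but the limiting equations for
Ising spins \cite{Gr96} are much harder to analyse. Spectral gap bounds for the
SK model with $N$ spins, such as those of \cite{EKZ,Wa26,BLO}, give exponential
decay at high temperature. The preprint \cite{OAI} shows that the critical
mixing time is $N^{2/3+o(1)}$, a statement about times which grow with $N$. To
our knowledge neither of the two predicted power laws had been proved.

In this paper we answer the question of \cite{DLP} in the affirmative
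(Theorem~\ref{thm:main} and Corollary~\ref{cor:DLP}) and prove both predictions
for the SK model, up to constants (Theorem~\ref{thm:SK}). We start from the
method of Bitseki Penda, Escobar-Bach and Guillin \cite{BEG} for bifurcating
Markov chains, which builds on \cite{Ma96,DGW}. They split the entropy along the
tree, and pass a change at one vertex to its descendants with the Wasserstein
contraction of the kernels. For empirical means, the squares of the resulting
effects add up. When the two contraction coefficients sum to $\sqrt2$, all
generations contribute equally \cite[Proposition~3.4]{BEG}, and for the Ising
model this is exactly the reconstruction threshold. We apply this scheme to the
variance, and measure the cost of transport by the Dirichlet form. Each step of
the transport then leaves a nonlinear error, and our main task is to show that
the errors are summable over scales. We begin with the definitions.

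\subsection{The Ising model as a tree-indexed Markov chain}

Let $\TT$ be a finite tree with root $o$. We write $|w|$ for the depth of a
vertex, $p(w)$ for its parent, and $x\le w$ when $x$ lies on the path from $o$
to $w$. The $k$-th generation is $\GG_k=\{w:|w|=k\}$, and $\TT$ has at most $h$
generations if $\GG_h=\emptyset$. We set
\[
\TT_w=\{x:x\ge w\},\qquad \TT_w^*=\TT_w\setminus\{w\},\qquad
\TT_{w,j}=\{x\in\TT_w:|x|<|w|+j\}.
\]

\begin{definition}[Ising model]
The Ising model on $\TT$ with coupling $K>0$ and real fields $(g_w)$ is the
probability measure on $\{-1,1\}^{\TT}$ given by
\[
\mu(\sigma)\propto\exp\Big(K\sum_{w\ne o}\sigma_w\sigma_{p(w)}
+\sum_w g_w\sigma_w\Big).
\]
We put $\theta=\tanh K$. The model is called free if all the fields vanish.
\end{definition}

A boundary condition amounts to a choice of fields. More generally, given the
spins outside a set $V$, the spins in $V$ form independent Ising models on the
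components of $V$, with the same coupling. We denote by $\EE_V$ and $\Var_V$ the
expectation and variance \emph{given the spins outside $V$}, and by $\|\cdot\|$
the norm of $L^2(\mu)$.

Summing over the spins of $\TT_w^*$ produces an effective field $H_w$ at $w$. So
$\mu$ is a tree-indexed Markov chain, with kernel from $p(w)$ to $w$
\begin{equation}\label{eq:kernel}
P_w(a,s)=\frac{e^{s(Ka+H_w)}}{2\cosh(Ka+H_w)}=\frac{1+s(m_w+\theta_wa)}2 .
\end{equation}
With $\tau=\tanh H_w$, one finds $m_w=\tau(1-\theta^2)/(1-\theta^2\tau^2)$ and
$\theta_w=\theta(1-\tau m_w)$. Hence
\begin{equation}\label{eq:contr}
0<\theta_w\le\theta(1-m_w^2).
\end{equation}
The number $\theta_w$ is the Wasserstein contraction coefficient of $P_w$ for
the trivial metric. We write $\eta_w=m_w+\theta_w\sigma_{p(w)}$ for the mean of
$\sigma_w$ given its parent. At the root we set $\eta_o=m_o=\EE\sigma_o$ and
$\theta_o=0$.

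\subsection{Glauber dynamics and Poincar\'e inequality}

The Glauber dynamics has generator $\Ll=\sum_w(\EE_{\{w\}}-\mathrm{Id})$. Its
Dirichlet form is $\Dd=\Dd_{\TT}$, where
$\Dd_V(f)=\sum_{w\in V}\EE\Var_{\{w\}}f$.

\begin{definition}[Relaxation and mixing times]
The relaxation time $\trel$ is the best constant in the Poincar\'e inequality
$\Var f\le\trel\,\Dd(f)$. The mixing time $\tmix$ is the first time at which,
from every initial state, the law of the dynamics is within $1/e$ of $\mu$ in
total variation.
\end{definition}

The relaxation time of a product is the largest relaxation time of its factors.
Suppose that all the conditional models on the components of $V$ have relaxation
time at most $\Lambda$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:dual}
|\EE[f\phi]|\le\|\phi\|\sqrt{\Lambda\,\Dd_V(f)}
\qquad\text{whenever }\EE_V\phi=0 .
\end{equation}

We will use the following two results in Section~\ref{sec:tree}.

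\begin{theorem}[{\cite[Theorem 3]{DLP}}]\label{thm:DLP}
Let $b\ge2$ and $b\theta^2=1$. The free model on the complete $b$-ary tree with
$h$ generations satisfies $\trel\ge c_bh^2$ and $\tmix\ge c_bh^3$, for some
$c_b>0$.
\end{theorem}

\begin{theorem}[Censoring, \cite{PW}]\label{thm:PW}
Start a ferromagnetic Ising model with arbitrary fields from the all-plus state,
and update a given sequence of sites. The resulting law is stochastically
dominated by the law obtained from any subsequence of these updates.
\end{theorem}

Unless a dependence is indicated, $c$ and $C$ are positive universal constants
which may change from line to line. A dyadic integer is one of $1,2,4,\dots$.

\section{Poincar\'e inequalities for the Ising model on trees}\label{sec:poinc}

For $\eps\in[0,1)$ we work under the following hypothesis. It puts no
restriction on the fields.

\begin{assumption}[$H(\eps)$]
There is an integer $b\ge2$ such that
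\begin{itemize}
\item[(a)] every vertex has at most $b$ children;
\item[(b)] $b\theta^2\le1-\eps$.
\end{itemize}
\end{assumption}

In particular $\theta^2\le1/2$ and $K<1$. The hypothesis is inherited by the
conditional models, and $H(0)$ includes the critical case. We read $1/0$ as
$\infty$.

\begin{theorem}\label{thm:main}
Under $H(\eps)$, if $\TT$ has at most $h$ generations, then
\[
\trel\le C\min(h,1/\eps)^2 .
\]
\end{theorem}

The proof needs some notation and four lemmas. In this section $v$ always ranges
over the children of $w$. Define
\[
\alpha_w=\prod_{o<x\le w}\theta_x,\qquad
\zeta_w=\frac{\sigma_w-\eta_w}{1-\eta_w^2}=\frac{\sigma_w}{1+\sigma_w\eta_w},
\qquad z_v=\theta_v\zeta_v .
\]
By \eqref{eq:contr} we have $\sum_v\alpha_v^2(1+m_v^2)\le\alpha_w^2$. Summing
over generations gives
\begin{equation}\label{eq:alpha}
\sum_{w\in\TT_x\cap\GG_k}\alpha_w^2\le\alpha_x^2,\qquad
\sum_{w\in\TT}\alpha_w^2\le h,\qquad \sum_{w\in\TT}\alpha_w^2m_w^2\le2 .
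\end{equation}
By \eqref{eq:kernel}, the variable $z_v$ describes the effect of flipping the
parent of $v$:
\begin{equation}\label{eq:ratio}
1-2\sigma_wz_v=\frac{P_v(-\sigma_w,\sigma_v)}{P_v(\sigma_w,\sigma_v)}
\in[e^{-4},e^{4}].
\end{equation}
For $j\ge1$ let $z_v^{(j)}=\EE_{\TT_{w,j}\setminus\{w\}}z_v$. This is a function
of $\sigma_w$ and of the spins of $\TT_v$ at distance $j$ from $w$. Given the
spins outside $\TT_w^*$, the variables $z_v^{(j)}$ are independent and centred.
Also $z_v^{(1)}=z_v$, and $z_v^{(j)}=0$ for $j\ge h$.

The first lemma replaces the additivity of entropy used in \cite{BEG}.
Decompositions of this kind are standard; see \cite{LY,MSW}.

\begin{lemma}\label{lem:chain}
For every $f$, we have
$\Var f\le\sum_w\EE\Var_{\TT_w}(\EE_{\TT_w^*}f)$.
\end{lemma}

\begin{proof}
The subtrees $\TT_v$ are independent given the spins outside $\TT_w^*$. The
Efron--Stein inequality gives
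\[
\EE\Var_{\TT_w}f=\EE\Var_{\TT_w}(\EE_{\TT_w^*}f)+\EE\Var_{\TT_w^*}f
\le\EE\Var_{\TT_w}(\EE_{\TT_w^*}f)+\sum_v\EE\Var_{\TT_v}f ,
\]
and we iterate from the root.
\end{proof}

The second lemma says that information about a spin decays like $1/j$ over $j$
generations. Estimates of this type are due to Pemantle and Peres \cite{PP} for
the free model and to \cite{DLP} for general boundary conditions. We give a
proof, using the symmetrised entropy as in \cite{FK}, because we need constants
independent of $b$.

\begin{lemma}\label{lem:info}
Under $H(\eps)$, for all $w$ and $j\ge1$,
\begin{align}
\EE_{\TT_w}\Big[\big(\EE_{\TT_{w,j}}(\sigma_w-\eta_w)\big)^2\Big]
&\le C(1-\eta_w^2)\,e^{-\eps j/2}/j,\label{eq:info1}\\
\sum_v\EE_{\TT_w^*}\big[(z_v^{(j)})^2\big]&\le C/j.\label{eq:info2}
\end{align}
\end{lemma}

\begin{proof}
Let $S(\nu,\nu')=\sum(\nu-\nu')\log(\nu/\nu')$, which is additive over products.
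Let $\nu_{w,j}^\pm$ be the law of the spins of $\TT_w\cap\GG_{|w|+j}$ given
$\sigma_w=\pm1$, and put $s_j=\max_wS(\nu_{w,j}^+,\nu_{w,j}^-)$. From
\eqref{eq:kernel} we get $s_1\le4bK\theta\le C$.

Fix a child $v$. Write $\nu^\pm=\nu_{v,j}^\pm$, $\bar\nu=(\nu^++\nu^-)/2$,
$y=\frac12\log(\nu^+/\nu^-)$ and $u=y\tanh y$, so that
$S(\nu^+,\nu^-)=4\int u\,d\bar\nu$. The factor of $\nu_{w,j+1}^a$ belonging to
$v$ is $\tilde\nu^a=\sum_sP_v(a,s)\nu^s$, and
\[
\tilde\nu^+-\tilde\nu^-=2\theta_v\bar\nu\tanh y,\qquad
\log\frac{\tilde\nu^+}{\tilde\nu^-}
=2\int_{H_v}^{H_v+y}\frac{\theta\,dx}{1+(1-\theta^2)\sinh^2x}.
\]
The integrand is at most $\theta/(1+x^2/2)$, and $|x|\ge|y|/4$ on at least half
of the interval. The integral is therefore at most
$\theta|y|\,(1-y^2/(64+2y^2))$ in absolute value. Since $u\le y^2$,
\[
S(\tilde\nu^+,\tilde\nu^-)\le4\theta^2\int\psi(u)\,d\bar\nu,
\qquad\psi(u)=u-\frac{u^2}{64+2u}.
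\]
The function $\psi$ is increasing and concave on $[0,\infty)$. Jensen's
inequality and a sum over $v$ give $s_{j+1}\le4(1-\eps)\psi(s_j/4)$. As
$s_j\le s_1\le C$, this implies $s_{j+1}\le(1-\eps)(s_j-cs_j^2)$. Hence
$s_j\le C/j$, and then
$s_j\le(1-\eps)^{\lfloor j/2\rfloor}s_{\lceil j/2\rceil}\le Ce^{-\eps j/2}/j$.

Now take $\nu^\pm=\nu_{w,j}^\pm$ and $\pi=(1+\eta_w)/2$. By Bayes' formula the
left side of \eqref{eq:info1} is
\[
4\pi^2(1-\pi)^2\sum\frac{(\nu^+-\nu^-)^2}{\pi\nu^++(1-\pi)\nu^-}
\le(1-\eta_w^2)\sum\frac{(\nu^+-\nu^-)^2}{\max(\nu^+,\nu^-)}
\le(1-\eta_w^2)s_j .
\]
By \eqref{eq:ratio}, $1-2\sigma_wz_v^{(j)}$ is the likelihood ratio of the
$v$-factors of $\nu_{w,j}^{-\sigma_w}$ and $\nu_{w,j}^{\sigma_w}$, and it lies in
$[e^{-4},e^4]$. On this interval $(x-1)^2\le C(x-1)\log x$, so the left side of
\eqref{eq:info2} is at most $Cs_j$.
\end{proof}

We next transport a flip of the root down the tree. Note that $\EE[f\zeta_o]$ is
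half the difference between the means of $f$ given $\sigma_o=1$ and given
$\sigma_o=-1$, and that
\begin{equation}\label{eq:root}
\Var\big(\EE[f\mid\sigma_o]\big)=(1-\eta_o^2)\,\EE[f\zeta_o]^2 .
\end{equation}
Let $U$ range over the sets of children of $w$, and write $n=|U|$ and
$z_U=\prod_{v\in U}z_v$. Define
\begin{gather*}
B_w=\sum_{U:\,n\ge1}(-2\sigma_w)^{n-1}z_U,\qquad
q_w=\sum_{U:\,n\ge2}\binom n2(-\sigma_w)^nz_U,\\
\rho_w=\sum_{U:\,n\ge3}\big(2^{n-1}-n(n-1)\big)(-\sigma_w)^{n-1}z_U .
\end{gather*}
Let $q_w^{(j)}$ and $\rho_w^{(j)}$ be the same polynomials in the variables
$z_v^{(j)}$. Their monomials are orthogonal under $\EE_{\TT_w^*}$, and the
coefficients of degree $n$ are at most $2^n$ in absolute value. By
\eqref{eq:info2}, the part of degree $n$ has conditional second moment at most
$(C/j)^n/n!$. Thus
\begin{equation}\label{eq:moments}
\EE_{\TT_w^*}[B_w^2]\le C,\qquad
\EE_{\TT_w^*}\big[(q_w^{(j)})^2\big]\le Cj^{-2},\qquad
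\EE_{\TT_w^*}\big[(\rho_w^{(j)})^2\big]\le Cj^{-3}.
\end{equation}

\begin{lemma}\label{lem:transport}
Put $d_w=\zeta_w-B_w-2(\sigma_w-\eta_w)q_w$ and $Y_w=\rho_w-2\eta_wq_w$. Then
$\EE_{\{w\}}(\zeta_w-B_w)=\EE_{\{w\}}d_w=0$, and under $H(0)$
\begin{equation}\label{eq:transport}
\zeta_o=\sum_w\alpha_wd_w+\sum_w\alpha_wY_w,\qquad
(1-\eta_o^2)\sum_w\alpha_w^2\|d_w\|^2\le Ch .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi_s=\prod_vP_v(s,\sigma_v)$. Given all the other spins, the probability
that $\sigma_w=s$ is proportional to $\frac12(1+s\eta_w)\Pi_s$. By
\eqref{eq:ratio},
\[
B_w=\frac{\sigma_w}2\Big(1-\prod_v(1-2\sigma_wz_v)\Big)
=\frac{\Pi_+-\Pi_-}{2\Pi_{\sigma_w}} .
\]
Summed against these weights, both $\zeta_w$ and $B_w$ give $(\Pi_+-\Pi_-)/2$.
Hence $\EE_{\{w\}}(\zeta_w-B_w)=0$. Next,
$q_w=\sum_{|U|=2}z_U\prod_{v\notin U}(1-\sigma_wz_v)$, so that
\begin{equation}\label{eq:q}
\Pi_{\sigma_w}q_w=\sum_{|U|=2}\ \prod_{v\in U}\frac{\theta_v\sigma_v}2
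\prod_{v\notin U}\frac{1+m_v\sigma_v}2
\quad\text{does not depend on }\sigma_w .
\end{equation}
It follows that $\EE_{\{w\}}[(\sigma_w-\eta_w)q_w]=0$, and so
$\EE_{\{w\}}d_w=0$.

Comparing coefficients shows that $B_w+2\sigma_wq_w=\sum_vz_v+\rho_w$, that is,
\[
\zeta_w-\sum_v\theta_v\zeta_v=d_w+Y_w .
\]
Multiply by $\alpha_w$ and sum over $w$: the left side telescopes to $\zeta_o$.
Finally, $\|d_w\|\le\|\zeta_w\|+C$ by \eqref{eq:moments}. We have
$(1-\eta_o^2)\|\zeta_o\|^2=1$, and
\[
\sum_{w\ne o}\alpha_w^2\|\zeta_w\|^2=\sum_w\alpha_w^2\sum_v\|z_v\|^2\le Ch
\]
by \eqref{eq:info2} with $j=1$ and \eqref{eq:alpha}.
\end{proof}

The last lemma is the main estimate. It shows that little is left of the errors
$Y_w$ once about $j$ generations have been resampled.

\begin{lemma}\label{lem:error}
Assume $H(0)$. There are numbers $\gamma_w$ with
$\sum_w\alpha_w^2\gamma_w^2\le C$, and functions $Y_w^{(j)}$ with $Y_w^{(1)}=Y_w$
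and $Y_w^{(j)}=0$ for $j\ge h$, such that for every $j\ge1$:
\begin{itemize}
\item[(a)] $\EE_V(Y_w-Y_w^{(j)})=0$ if $V$ contains all $x$ with
$|w|-j/2\le|x|<|w|+j$;
\item[(b)] for every $W\subset\TT$,
\[
\Big\|\sum_{w\in W}\alpha_wY_w^{(j)}\Big\|^2
\le C\sum_{w\in W}\alpha_w^2\big(j^{-12/5}+j^{-2}\gamma_w^2\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Set $\gamma_w=\sum_{x\le w}\theta^{|w|-|x|}|m_x|$. Then
$\gamma_w^2\le C\sum_{x\le w}\theta^{|w|-|x|}m_x^2$, and \eqref{eq:alpha} gives
$\sum_w\alpha_w^2\gamma_w^2\le C\sum_x\alpha_x^2m_x^2\le C$.

Let $\ell\ge0$ be the integer with $b^\ell\le\sqrt j<b^{\ell+1}$. Let $a=a(w)\le w$
be the vertex of depth $\max(|w|-\ell,0)$, and put $D=\{x\in\TT_a:|x|<|w|+j\}$.
We define
\[
\eta_w^{(j)}=\EE_{D\cup\TT_w}\eta_w,\qquad
Y_w^{(j)}=\rho_w^{(j)}-2\eta_w^{(j)}q_w^{(j)} .
\]
The values for $j=1$ and $j\ge h$ are as stated.

\smallskip
\emph{Proof of (a).} Since $\ell\le j/2$, it suffices to treat $V=D$. By
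conditional independence, $q_w^{(j)}$ and $\rho_w^{(j)}$ are the images of $q_w$
and $\rho_w$ under $\EE_{\TT_{w,j}\setminus\{w\}}$. In particular
$\EE_D(\rho_w-\rho_w^{(j)})=0$.

Let $\phi$ be a function of the spins outside $D$. To compute
$\EE_{\TT_w}[\phi q_w]$, first average $\phi$ over the sets $\TT_v^*$, then sum
over the spins $\sigma_v$ against the weight \eqref{eq:q}. Neither step involves
$\sigma_w$, so the final average over $\sigma_w$ given its parent has no effect.
Thus $\EE_{\TT_w}[\phi q_w]$ depends only on the spins outside $D\cup\TT_w$.
Consequently
\[
\EE[\phi\,\eta_wq_w]=\EE[\phi\,\eta_w^{(j)}q_w]=\EE[\phi\,\eta_w^{(j)}q_w^{(j)}],
\]
which proves (a).

\smallskip
\emph{Proof of (b).} Iterating the relation
$\eta_x=m_x+\theta_x(\sigma_{p(x)}-\eta_{p(x)})+\theta_x\eta_{p(x)}$ gives
\[
\eta_w=\bar\eta_w+\sum_{a\le x<w}\frac{\alpha_w}{\alpha_x}(\sigma_x-\eta_x),
\qquad
\bar\eta_w=\sum_{a\le x\le w}\frac{\alpha_w}{\alpha_x}m_x
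+\frac{\alpha_w}{\alpha_a}\theta_a\sigma_{p(a)} .
\]
The last term is absent if $a=o$. Otherwise it is at most
$\theta^{\ell+1}\le j^{-1/4}$ in absolute value. For $a\le x<w$ we have
$\TT_{x,j}\subset D$ and $\alpha_w/\alpha_x\le\theta^{|w|-|x|}$. Using
\eqref{eq:info1} for these $x$, we obtain
\begin{equation}\label{eq:eta}
|\bar\eta_w|\le\gamma_w+j^{-1/4},\qquad
\|\eta_w^{(j)}-\bar\eta_w\|^2\le C/j .
\end{equation}
Write $Y_w^{(j)}=Y_w'+Y_w''$, where
\[
Y_w'=\rho_w^{(j)}-2\bar\eta_wq_w^{(j)},\qquad
Y_w''=-2(\eta_w^{(j)}-\bar\eta_w)\,q_w^{(j)} .
\]
The factors $\bar\eta_w$ and $\eta_w^{(j)}$ do not involve the spins of $\TT_w$.
So \eqref{eq:moments} and \eqref{eq:eta} give
\begin{equation}\label{eq:norms}
\|Y_w'\|^2\le C(j^{-5/2}+j^{-2}\gamma_w^2),\qquad \|Y_w''\|^2\le Cj^{-3}.
\end{equation}

Every monomial of $Y_w'$ and $Y_w''$ contains centred factors from at least two
subtrees $\TT_v$. Both functions are therefore orthogonal to any function which
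involves the spins of at most one of these subtrees, together with any spins
outside $\TT_w^*$.

The function $Y_x'$ involves only $\TT_x$ and ancestors of $x$. If $x\not\le w$,
this set meets at most one $\TT_v$, so $Y_x'\perp Y_w'$. For distinct $x$ and
$w$ we cannot have both $x\le w$ and $w\le x$. Hence the $Y_w'$ are pairwise
orthogonal.

The function $Y_x''$ involves only $\TT_{a(x)}$ and the parent of $a(x)$. In the
same way, $Y_x''\perp Y_w''$ unless $a(x)\le w$ and $a(w)\le x$. In that case the
last common ancestor of $x$ and $w$ is within distance $\ell$ of both. For a
given $w$, the number of such $x$ is at most $2(\ell+1)b^\ell\le Cj^{3/5}$.
Therefore
\[
\Big\|\sum_{w\in W}\alpha_wY_w^{(j)}\Big\|^2
\le2\sum_{w\in W}\alpha_w^2\|Y_w'\|^2
+Cj^{3/5}\sum_{w\in W}\alpha_w^2\|Y_w''\|^2 ,
\]
and (b) follows from \eqref{eq:norms}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
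Let $\Lambda_h$ be the supremum of $\trel$ over all models with at most $h$
generations which satisfy $H(0)$, for all $b$, $\theta$ and fields.

\smallskip
\emph{Step 1: $\Lambda_h$ is finite.} We have $\Lambda_1=1$. Write
$\zeta_o=(\zeta_o-B_o)+B_o$. The first term is annihilated by $\EE_{\{o\}}$ and
the second by $\EE_{\TT_o^*}$. By \eqref{eq:root}, \eqref{eq:dual} and
\eqref{eq:moments}, we get
$\Var(\EE[f\mid\sigma_o])\le C\Lambda_{h-1}\Dd(f)$. Also
$\EE\Var_{\TT_o^*}f\le\Lambda_{h-1}\Dd(f)$. Hence $\Lambda_h\le C\Lambda_{h-1}$.

\smallskip
\emph{Step 2: $\Lambda_h\le Ch^2$.} For dyadic $j<h$ and $i\ge0$, set
\[
S_{j,i}=\sum_{ij\le|w|<(i+1)j}\alpha_w\big(Y_w^{(j)}-Y_w^{(2j)}\big),\qquad
V_{j,i}=\{x:(i-1)j\le|x|<(i+3)j\}.
\]
Then $\sum_w\alpha_wY_w=\sum_{j,i}S_{j,i}$. Lemma~\ref{lem:error} and
\eqref{eq:alpha} give
\[
\EE_{V_{j,i}}S_{j,i}=0,\qquad
\sum_i\|S_{j,i}\|^2\le C(hj^{-12/5}+j^{-2})\le Chj^{-12/5}.
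\]
The components of $V_{j,i}$ have at most $\min(4j,h)$ generations, and for fixed
$j$ each vertex lies in at most four of the sets $V_{j,i}$. By \eqref{eq:dual} and the
Cauchy--Schwarz inequality,
\[
\sum_i|\EE[fS_{j,i}]|\le Cj^{-6/5}\sqrt{h\,\Lambda_{\min(4j,h)}\,\Dd(f)} .
\]
Similarly $|\EE[fd_w]|\le\|d_w\|\Dd_{\{w\}}(f)^{1/2}$. With \eqref{eq:root} and
\eqref{eq:transport} this yields
\[
\Var\big(\EE[f\mid\sigma_o]\big)\le Ch\,Q_h^2\,\Dd(f),\qquad
Q_h=1+\sum_{j<h\text{ dyadic}}j^{-6/5}\Lambda_{\min(4j,h)}^{1/2}.
\]
Apply this to the conditional model on each $\TT_w$ and use
Lemma~\ref{lem:chain}. Each vertex lies in at most $h$ of the sets $\TT_w$, so
$\Lambda_h\le Ch^2Q_h^2$.

Let $k_h=\max_{i\le h}\Lambda_i^{1/2}/i$, which is finite by Step 1. Since $Q_h$
is nondecreasing, splitting its sum at any integer $j_0$ gives
\[
k_h\le CQ_h\le C\Lambda_{4j_0}^{1/2}+Cj_0^{-1/5}k_h .
\]
We fix $j_0$ with $Cj_0^{-1/5}\le1/2$. Then $k_h$ is bounded by a universal
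constant.

\smallskip
\emph{Step 3: the bound $C/\eps^2$.} Let
$\xi=(\sigma_o-\eta_o)/(1-\eta_o^2)^{1/2}$ and $\xi_j=\EE_{\TT_{o,j}}\xi$. Then
$\Var(\EE[f\mid\sigma_o])=\EE[f\xi]^2$, and $\xi_j=0$ for $j\ge h$. Since
$\|\xi_j-\xi_{2j}\|\le\|\xi_j\|$, Step 2, \eqref{eq:info1} and \eqref{eq:dual}
give
\begin{equation}\label{eq:dyadic}
|\EE[f(\xi-\xi_1)]|\le\sqrt{\Dd_{\{o\}}(f)},\qquad
|\EE[f(\xi_j-\xi_{2j})]|\le Ce^{-\eps j/4}\sqrt{j\,\Dd_{\TT_{o,2j}}(f)} .
\end{equation}
Suppose $\eps>0$ and put $a_j=je^{-\eps j/4}$. The sum of $a_j$ over dyadic $j$
is at most $C/\eps$. By the Cauchy--Schwarz inequality,
\[
\Var\big(\EE[f\mid\sigma_o]\big)\le\frac C\eps\sum_{j\text{ dyadic}}
\frac{a_j}j\,\Dd_{\TT_{o,2j}}(f).
\]
Apply this in each $\TT_w$. As $\sum_w\Dd_{\TT_{w,2j}}(f)\le2j\Dd(f)$,
Lemma~\ref{lem:chain} gives $\Var f\le C\eps^{-2}\Dd(f)$.
\end{proof}

\begin{remark}
The bound $|\eta_w|\le1$ would give only $j^{-2}$ in Lemma~\ref{lem:error}(b).
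Every dyadic scale would then contribute equally to $Q_h$, and Step 2 would not
close. The gain comes from averaging $\eta_w$ as well. Its deterministic part
cannot be averaged away, but by \eqref{eq:contr} it costs a loss of contraction.
This has a counterpart in physics: the autocorrelation exponent is expected to
differ from $1/2$ when the three-spin cumulants do not vanish \cite{CFL}.
\end{remark}

\section{Critical slowing down on trees}\label{sec:tree}

\subsection{Relaxation and mixing times}

The lower bounds rest on a weighted sum of spins, as in \cite{DLP}.

\begin{lemma}\label{lem:test}
Consider a free model satisfying $H(0)$, and let $j\ge1$. Suppose that every
vertex of depth less than $j-1$ has at least $b'$ children, where
$b'\theta^2\ge1-1/j$. Then there is a centred function $F$ with
\[
\EE[F\sigma_o]=1,\qquad cj\le\|F\|^2\le Cj,\qquad\Dd(F)\le C/j .
\]
\end{lemma}

\begin{proof}
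Let $\omega_o=1$, and divide each $\omega_w$ equally among the children of $w$.
For $k<j$, the sum $M_k=\theta^{-k}\sum_{w\in\GG_k}\omega_w\sigma_w$ is a
martingale with $M_0=\sigma_o$. The sum $\chi_k$ of the squares of its
coefficients satisfies $1\le(b\theta^2)^{-k}\le\chi_k\le(b'\theta^2)^{-k}\le e$,
and $\|M_k-M_{k-1}\|^2=(1-\theta^2)\chi_k$. Take $F=j^{-1}\sum_{k<j}M_k$. The
first two claims follow from the orthogonality of the increments, and
$\Dd(F)\le j^{-2}\sum_{k<j}\chi_k$.
\end{proof}

\begin{prop}\label{prop:mix}
Assume $H(\eps)$, that $\TT$ has at most $h$ generations, and that $|g_w|\le g$
for all $w$. Then $\tmix\le C_{b,g}\,h\min(h,1/\eps)^2$.
\end{prop}

\begin{proof}
Let $\Lambda$ be the bound of Theorem~\ref{thm:main}. Let $\pi_w$ be the law of
the spins of $\TT_w$ given $\sigma_{p(w)}=1$, with $\pi_o=\mu$. Start from the
all-plus state and run stages $k=h-1,\dots,0$, each of duration $s$. In stage
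$k$, keep only the updates at depth at least $k$.

We claim that for a suitable $s=C_{b,g}\Lambda$, after stage $k$ the subtrees
$\TT_w$, $w\in\GG_k$, are independent and each has $\chi^2$-divergence at most
$1/b$ from $\pi_w$. Argue by induction. At the start of the stage $\sigma_w=1$,
and under $\pi_w(\cdot\mid\sigma_w=1)$ the subtrees of the children have law
$\bigotimes_v\pi_v$. So the density with respect to $\pi_w$ has second moment at
most $(1+1/b)^b/\pi_w(\sigma_w=1)\le C_{b,g}$. During the stage the subtrees
evolve independently, and each divergence is multiplied by at most
$e^{-2s/\Lambda}$. This proves the claim.

Now keep all updates for a further time $s'$. By Theorem~\ref{thm:PW}, applied
conditionally on the clocks, the uncensored dynamics from the all-plus state
satisfies $\EE\sigma_w(hs+s')\le\mu(\sigma_w)+e^{-s'/\Lambda}$ for every $w$. The
reverse bound holds from the all-minus state. In the monotone coupling of all
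initial states, some disagreement thus remains with probability at most
$|\TT|e^{-s'/\Lambda}$. Since $|\TT|\le b^h$, it suffices to take
$s'=\Lambda(1+h\log b)$.
\end{proof}

\begin{corollary}\label{cor:DLP}
On the complete $b$-ary tree with $h$ generations and $b\theta^2=1-\eps$, the
free model satisfies
\[
c\min(h,1/\eps)^2\le\trel\le C\min(h,1/\eps)^2 .
\]
If $b\theta^2=1$, then also $c_bh^3\le\tmix\le C_bh^3$. The upper bounds hold
under every boundary condition on the leaves.
\end{corollary}

\begin{proof}
A boundary condition produces fields bounded by $b$, so the upper bounds follow
from Theorem~\ref{thm:main} and Proposition~\ref{prop:mix}. For the lower bounds,
use Lemma~\ref{lem:test} with $j=\min(h,\lfloor1/\eps\rfloor)$, and
Theorem~\ref{thm:DLP}.
\end{proof}

\subsection{Autocorrelation of the root spin}

For a free model, let $A(t)=\EE[\sigma_o\,e^{t\Ll}\sigma_o]$. By the spectral
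theorem, $A(t)=\int e^{-tx}\kappa(dx)$ for a probability measure $\kappa$ on
$[1/\trel,\infty)$ with mean $\Dd(\sigma_o)\le1$. In particular $A$ is
decreasing and log-convex, and $A(t)\ge e^{-t}$.

\begin{prop}\label{prop:auto}
There is a universal $C_0\ge1$ such that every free model satisfying $H(\eps)$
has the following properties.
\begin{itemize}
\item[(a)] For $t>0$, we have $A(t)\le Ct^{-1/2}e^{-c\eps^2t}$.
\item[(b)] Let $t\ge1$ and $\delta\in[0,1)$. If every vertex of depth less than
$C_0\sqrt t$ has at least $b'$ children, where $b'\theta^2\ge1-\delta$, then
$A(t)\ge ct^{-1/2}e^{-C\delta^2t}$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $f=e^{t\Ll}\sigma_o$. Then $\|f\|^2\le A(t)$, and $\Dd(f)\le A(t)/t$
because $xe^{-tx}\le1/t$. In \eqref{eq:dyadic} we now have $\xi=\sigma_o$. For
dyadic $j$, summing the scales below $j$ and bounding $\|\xi_j\|$ by
\eqref{eq:info1} gives
\[
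A(t)=\EE[f(\xi-\xi_j)]+\EE[f\xi_j]
\le C\sqrt{A(t)}\,\Big(\sqrt{j/t}+1/\sqrt j\Big).
\]
For $t\ge1$, taking $j\le\sqrt t<2j$ yields $A(t)\le Ct^{-1/2}$. This bound is
trivial for $t<1$. We conclude with $A(t)\le A(t/2)e^{-t/(2\trel)}$ and
Theorem~\ref{thm:main}.

(b) Put $t_0=(2C_0\delta)^{-2}$. For $1\le s\le\min(t,t_0)$ and
$j=\lceil C_0\sqrt s\rceil$ we have $\delta j\le1$, so Lemma~\ref{lem:test}
applies. Since $(1-e^{-sx})^2/x\le\int_0^se^{-ux}du$, the spectral theorem and
(a) give
\begin{align*}
1&=\EE[F\,e^{s\Ll}\sigma_o]+\EE[F\,(\mathrm{Id}-e^{s\Ll})\sigma_o]\\
&\le\|F\|\sqrt{A(2s)}+\Big(\Dd(F)\int_0^sA(u)\,du\Big)^{1/2}
\le C\sqrt{jA(s)}+CC_0^{-1/2}.
\end{align*}
Here $C$ does not depend on $C_0$. We fix $C_0$ so that the last term is at most
$1/2$, and obtain $A(s)\ge cs^{-1/2}$. This proves (b) when $t\le t_0$.

If $1\le t_0<t$, then $A(t_0)/A(t_0/2)\ge c$ by (a). Log-convexity gives
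\[
A(t)\ge A(t_0)\Big(\frac{A(t_0)}{A(t_0/2)}\Big)^{2(t-t_0)/t_0}
\ge ct^{-1/2}e^{-Ct/t_0}.
\]
If $t_0<1$, we use $A(t)\ge e^{-t}\ge e^{-t/t_0}$.
\end{proof}

\section{Application to the Sherrington--Kirkpatrick model}

Let $J$ be a symmetric $N\times N$ matrix with zero diagonal, and let
\[
\mu_J(\sigma)=Z^{-1}\exp\Big(\sum_{u<v}J_{uv}\sigma_u\sigma_v\Big),
\qquad\sigma\in\{-1,1\}^N .
\]
Write $\partial_wf=\frac12(f|_{\sigma_w=1}-f|_{\sigma_w=-1})$ and
$\tau_w=\tanh(\sum_uJ_{wu}\sigma_u)$. The Glauber dynamics of $\mu_J$ has
generator $\Ll_Jf=\sum_w(\tau_w-\sigma_w)\partial_wf$. In the SK model the
$J_{uv}$, $u<v$, are independent with law $\mathcal N(0,\beta^2/N)$. The
equilibrium autocorrelation is the random variable
\[
A_N(t)=\frac1N\sum_{v=1}^N\mu_J\big(\sigma_v\,e^{t\Ll_J}\sigma_v\big).
\]

\begin{theorem}\label{thm:SK}
There are universal constants $c,C>0$ such that for every $\beta\in(0,1]$ and
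$t\ge1$, with probability tending to one as $N\to\infty$,
\[
\frac c{\sqrt t}\,e^{-C(1-\beta)^2t}\le A_N(t)
\le\frac C{\sqrt t}\,e^{-c(1-\beta)^2t}.
\]
\end{theorem}

We reduce the theorem to Proposition~\ref{prop:auto} with two known devices. One
is the planting argument of \cite{AC}. The other is Lindeberg's replacement
method \cite{Ch06}, which we use to pass to a sparse graph of large degree; for
free energies such a comparison was made in \cite{DMS}. Both require some
regularity of the dynamics in $J$.

Fix $\beta$ and $t$. Let $M(\sigma)=\sum_v\sigma_v$, let $\mathbf1$ be the
all-plus state, and set
\[
\Phi(J)=N^{-1}(e^{t\Ll_J}M)(\mathbf1)\in[-1,1].
\]
Multiplying each spin by its initial value shows that
\begin{equation}\label{eq:gauge}
A_N(t)=\sum_\sigma\mu_J(\sigma)\,\Phi(J^\sigma),\qquad
J^\sigma_{uv}=\sigma_u\sigma_vJ_{uv}.
\end{equation}
Let $\phi_{uv}(x)$ be the value of $\Phi$ when $J_{uv}=J_{vu}$ is replaced by
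$x$.

\begin{lemma}\label{lem:smooth}
Let $L\ge1$ and $\|J\|_{\mathrm{op}}\le L$. There are numbers $G_u\ge0$ with
$\sum_uG_u^2\le C_{L,t}N$ such that
\[
|\phi_{uv}^{(k)}(x)|\le(G_u+G_v)/N\qquad
\text{for }u<v,\quad|x|\le L,\quad k=1,2,3 .
\]
\end{lemma}

\begin{proof}
We first prove a gradient bound, in the manner of Bakry and \'Emery \cite{BE}.
Write $\Ll=\Ll_J$ and $a_{uw}=\partial_u\tau_w$. The product rule
$\partial_u(fg)=f\partial_ug+g\partial_uf-2\sigma_u\partial_uf\,\partial_ug$
gives
\begin{gather*}
\partial_u\Ll f=\Ll\partial_uf-\partial_uf+\sum_wa_{uw}\partial_wf
-2\sigma_u\sum_wa_{uw}\partial_w\partial_uf,\\
\Ll(g^2)-2g\Ll g=2\sum_w(1-\sigma_w\tau_w)(\partial_wg)^2
\ge\sum_w(1-\tau_w^2)(\partial_wg)^2 .
\end{gather*}
By Taylor's formula and the bound $|(\log\tanh')'|\le2$,
\[
|a_{uw}-J_{uw}(1-\tau_w^2)|\le J_{uw}^2,\qquad
|a_{uw}|\le e^{4L}|J_{uw}|(1-\tau_w^2).
\]
Since $\sum_wJ_{uw}^2\le L^2$, it follows that $\|a\|_{\mathrm{op}}\le L+L^2$ and
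$\sum_wa_{uw}^2/(1-\tau_w^2)\le e^{8L}L^2$. Let $f_s=e^{s\Ll}M$ and
$\Gamma_s=\sum_u(\partial_uf_s)^2$. Then
\[
\Big(\frac d{ds}-\Ll\Big)\Gamma_s\le2\|a\|_{\mathrm{op}}\Gamma_s
+\sum_{u,w}\Big(4|a_{uw}\,\partial_uf_s\,\partial_w\partial_uf_s|
-(1-\tau_w^2)(\partial_w\partial_uf_s)^2\Big)\le C_L\Gamma_s .
\]
As $\Gamma_0=N$, the maximum principle gives $\Gamma_s\le e^{C_Ls}N$ at every
configuration.

Let $\sigma(s)$ be the dynamics with couplings $J$ started from $\mathbf1$. A
superscript $x$ will indicate that $J_{uv}$ has been replaced by $x$. By
Duhamel's formula,
\begin{equation}\label{eq:duhamel}
\phi_{uv}(x)-\Phi(J)=\frac1N\int_0^t\EE\Big[Z_s(x)\sum_{w\in\{u,v\}}
\big((\tau_w^x-\tau_w)\,\partial_wf_{t-s}\big)(\sigma(s))\Big]ds .
\end{equation}
Here $Z_s(x)$ is the likelihood ratio of the two dynamics up to time $s$. It is
the product, over the updates at $u$ and $v$, of
$(1+\sigma'\tau_w^x)/(1+\sigma'\tau_w)$, where $w$ is the updated site and
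$\sigma'$ its new spin. The logarithm of each factor vanishes at $x=J_{uv}$, and
its first three derivatives in $x$ are bounded by $2$. Let $n$ be the number of
updates at $u$ and $v$ before time $t$, a Poisson variable of mean $2t$. For
$|x|\le L$, the function $Z_s$ and its first three derivatives are bounded by
$C(1+n)^3e^{4Ln}$, whose $L^2$ norm is at most $C_{L,t}$. The function
$\tau_w^x-\tau_w$ and its first three derivatives are bounded by $2$.
Differentiating \eqref{eq:duhamel} and using the Cauchy--Schwarz inequality, we
obtain the claimed bound with
\[
G_u^2=C_{L,t}\int_0^t\EE\big[(\partial_uf_{t-s})^2(\sigma(s))\big]\,ds .
\]
The gradient bound shows that $\sum_uG_u^2\le C_{L,t}N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SK}]
All limits are taken as $N\to\infty$, with $\beta$ and $t$ fixed. All matrices
are symmetric with zero diagonal, and $L$ is a large universal constant.

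\smallskip
\emph{Step 1: planting.} Let $J^*$ have independent entries with law
$\mathcal N(\beta^2/N,\beta^2/N)$. The convex set
$\{\|J\|_{\mathrm{op}}\le L\}$ contains $J^*$ outside an event of probability at
most $e^{-cN}$. On this set, Lemma~\ref{lem:smooth} shows that $\Phi$ is
$C_{L,t}$-Lipschitz for the Euclidean norm of the entries. Extend it to a
$[-1,1]$-valued function with the same Lipschitz constant and apply Gaussian
concentration. For every $\delta>0$ we obtain $\lambda>0$ such that, for large
$N$,
\begin{equation}\label{eq:conc}
\PP\big(|\Phi(J^*)-\EE\Phi(J^*)|>\delta\big)\le e^{-2\lambda N}.
\end{equation}

Now draw $J$ from the SK law and $\sigma$ from $\mu_J$. If their joint law is
reweighted by $Z/\EE Z$, then $J^\sigma$ has the law of $J^*$. So
\eqref{eq:conc} gives
\[
\PP\big(|\Phi(J^\sigma)-\EE\Phi(J^*)|>\delta\big)
\le\PP(Z<e^{-\lambda N}\EE Z)+e^{-\lambda N}.
\]
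For $\beta<1$, it is proved in \cite{ALR} that $N^{-1}\log(Z/\EE Z)\to0$ in
probability, so the right side tends to zero. The same holds for $\beta=1$ by
comparison with $\beta$ close to $1$. Indeed $\EE Z=2^Ne^{\beta^2(N-1)/4}$, and
for fixed $J/\beta$ the function $\log Z$ is nondecreasing in $\beta\ge0$, being
convex with zero derivative at $0$. By \eqref{eq:gauge},
\begin{equation}\label{eq:step1}
A_N(t)-\EE\Phi(J^*)\to0\quad\text{in probability.}
\end{equation}

\smallskip
\emph{Step 2: dilution.} Put
\[
d=(\log N)^{3/2},\qquad b=\lceil d+d^{9/10}\rceil,\qquad
\theta=\beta/\sqrt b,\qquad K=\operatorname{artanh}\theta .
\]
Let $X_1$ equal $\pm K$ with probability $d(1\pm\theta)/(2N)$, and $0$ otherwise.
Let $X_0$ be an entry of $J^*$ conditioned to lie in $[-K,K]$. The excluded event
has probability smaller than any power of $1/N$. For $i=0,1$,
\begin{equation}\label{eq:match}
N\EE X_i\to\beta^2,\qquad N\EE X_i^2\to\beta^2,\qquad N\EE|X_i|^3\to0 .
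\end{equation}
For $s\in[0,1]$, let $J(s)$ have independent entries, each distributed as $X_1$
with probability $s$ and as $X_0$ otherwise. Then
$\EE\Phi(J(0))=\EE\Phi(J^*)+o(1)$.

We use the following bound \cite[Corollary~3.12 and Remark~3.13]{BvH}. Suppose
that a symmetric $N\times N$ matrix has independent centred entries bounded by
$K'$, and that the variances in each row sum to at most $\varsigma^2$. Then its
norm exceeds $C\varsigma+x$ with probability at most $Ne^{-cx^2/K'^2}$. We apply
this to $J(s)-\EE J(s)$, with $K'=2K$ and $\varsigma^2=2$. For large $N$ we have
$\|\EE J(s)\|_{\mathrm{op}}\le2$, so uniformly in $s$
\[
\PP(\|J(s)\|_{\mathrm{op}}>L)\le Ne^{-cd}=o(N^{-2}).
\]

With $\phi_{uv}$ built from $J(s)$, and $X_0,X_1$ independent of $J(s)$,
\[
\frac d{ds}\EE\Phi(J(s))=\EE\sum_{u<v}\big(\phi_{uv}(X_1)-\phi_{uv}(X_0)\big).
\]
The event $\|J(s)\|_{\mathrm{op}}>L$ contributes $o(1)$. On its complement,
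condition on $J(s)$ and expand $\phi_{uv}$ to second order at $0$. By
\eqref{eq:match} and Lemma~\ref{lem:smooth}, the conditional mean of the sum is
bounded by $o(N^{-2})\sum_{u<v}(G_u+G_v)=o(1)$, uniformly. Hence
\begin{equation}\label{eq:step2}
\EE\Phi(J^*)=\EE\Phi(J(1))+o(1).
\end{equation}

\smallskip
\emph{Step 3: reduction to a tree.} By exchangeability, $\EE\Phi(J(1))$ is the
mean of $\sigma_o(t)$ at a fixed site $o$, for the dynamics with couplings $J(1)$
started from $\mathbf1$. The nonzero couplings form an Erd\H os--R\'enyi graph
with edge probability $d/N$. Let $\TT$ be the subgraph induced by the ball of
radius $R=\lceil(\log N)^{9/10}\rceil$ around $o$. By the Chernoff bound, with
probability $1-o(1)$ all degrees lie within $d^{9/10}$ of $d$. Since
$b^{2R+1}=N^{o(1)}$, exploring the ball shows that $\TT$ is also a tree with
probability $1-o(1)$. We condition on a graph with these two properties.

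Couple the dynamics on the whole graph with the dynamics on $\TT$ alone, both
started from $\mathbf1$, using the same clocks and maximally coupled updates. Let
$\Delta_w(s)$ be the probability that they differ at $w$ at time $s$. For
$|w|<R$ we have $\Delta_w(s)\le K\int_0^s\sum_{x\sim w}\Delta_x(u)\,du$. By
iteration, $\Delta_o(t)\le(bKt)^R/R!$. This tends to zero, because
$bK=O((\log N)^{3/4})$.

On $\TT$, the signs of the couplings are independent with mean $\theta$. Multiply
each spin by the product of the signs along its path to $o$. We obtain the
Glauber dynamics of the free Ising model on $\TT$ with coupling $K$, with initial
law $\mu(\cdot\mid\sigma_o=1)$. By symmetry, the mean of $\sigma_o(t)$ in this
dynamics is the autocorrelation $A(t)$ of the tree.

This model satisfies $H(1-\beta^2)$. Every vertex of depth less than $R$ has at
least $b'=\lfloor d-d^{9/10}\rfloor-1$ children, where $R\to\infty$ and
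$b'\theta^2\to\beta^2$. Proposition~\ref{prop:auto} therefore gives
\[
ct^{-1/2}e^{-C(1-\beta^2)^2t}-o(1)\le\EE\Phi(J(1))
\le Ct^{-1/2}e^{-c(1-\beta^2)^2t}+o(1).
\]
Since $1-\beta\le1-\beta^2\le2(1-\beta)$, the theorem follows from
\eqref{eq:step1} and \eqref{eq:step2}, after a change of the constants.
\end{proof}

\begin{remark}
In Theorem~\ref{thm:SK} the limit $N\to\infty$ is taken at fixed time, as in the
physical predictions. The theorem makes no claim about the spectral gap of the
finite SK model. It also does not identify the amplitude of the $t^{-1/2}$ decay
predicted in \cite{Sz26}.
\end{remark}

\end{document}
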